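\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{The scaling hypothesis for planar percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the scaling hypothesis for site percolation on the triangular lattice. Uniformly in $p$, the mean number per site of clusters with exactly $n$ sites is $n^{-187/91}\big(f((p-\frac12)n^{36/91})+o(1)\big)$, where $f$ is a positive continuous function. We also count lattice animals asymptotically, by size and perimeter, in the critical window. Pure power laws for the one-arm probability, the percolation probability and the mean cluster size are established, as well as a scaling form of the equation of state.
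\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Colour each site of the triangular lattice black with probability $p$ and white with probability $q=1-p$, independently. Let $\cC$ be the black cluster of the origin. The mean number per site of clusters with exactly $n$ sites is
\[
\kappa_n(p):=\frac1n\,\PP_p\big[|\cC|=n\big].
\]
Since the 1970s, the physical theory of the phase transition has rested on one assumption about these numbers, the {\bf scaling hypothesis} \cite{EG,Sta}, \cite[Chapter 9]{Gri}. It says that for two exponents $\tau,\sigma$ and one function $f$,
\begin{equation}\label{e.hyp}
\kappa_n(p)\sim n^{-\tau}f\big((p-p_c)\,n^{\sigma}\big).
\end{equation}
The power laws for the thermodynamic quantities, the relations between their exponents and the equation of state are then derived by summing over $n$.

The rigorous theory reached these consequences by another route, and in a weaker form. Kesten \cite{Kes87} proved scaling relations directly. Together with conformal invariance \cite{Smi}, they give for instance $\theta(p):=\PP_p[|\cC|=\infty]=(p-\frac12)^{5/36+o(1)}$, see \cite{LSW02,SW}. Garban, Pete and Schramm \cite{GPS18} then constructed the scaling limit in the critical window. It is the natural object from which $f$ should come.

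Two things separate that limit from \eqref{e.hyp}. First, a scaling limit sees events such as $\{|\cC|\ge n\}$, and carries no information on a single value of $|\cC|$. Second, its normalization is known only up to a slowly varying factor. In this paper we deal with both, and prove \eqref{e.hyp} as it is stated above.

\subsection{Lattice animals}

The hypothesis is also a statement in enumerative combinatorics.

\begin{definition}
An {\bf animal} is a finite connected set $A$ of sites, considered up to translation. Its {\bf perimeter} $\partial A$ is the set of sites outside $A$ that have a neighbour in $A$. We write $a_{n,t}$ for the number of animals with $|A|=n$ and $|\partial A|=t$.
\end{definition}

Then $\kappa_n(p)=\sum_t a_{n,t}\,p^nq^t$. Leath \cite{Lea} proposed a scaling form for the individual terms of this sum, with Gaussian fluctuations of the perimeter. We will obtain their exact asymptotics.

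\subsection{Links to the existing literature}

\begin{itemize}
\item Bounds up to constants for $\PP_p[|\cC|\ge n]$, in terms of arm probabilities, come from \cite{Kes87,Ngu,BCKS}. The limiting area measure of critical clusters was built in \cite{GPS13}, and the limit law of their sizes in \cite{CCK}. Yao \cite{Yao} proved that near-critical cluster boundaries converge. We know of no earlier pointwise estimate on $\kappa_n(p_c)$ with the right exponent.

\item Van den Berg and Conijn \cite{BC} used the independent interiors of black circuits to show that the sizes of large critical clusters do not concentrate. We use the same source of independence, on every scale. Bounding a characteristic function by conditioning on a decoupling set is a classical route to local limit theorems \cite{DT}.

\item Schramm \cite[Problem 3.1]{Sch} asked for sharp estimates on arm probabilities. Du, Gao, Li and Zhuang \cite{DGLZ} gave them in the half-plane, and for polychromatic arms in the plane. They left the one-arm probability open, because it is not described by one chordal exploration. Power-law rates in Cardy's formula for a fixed domain are due to \cite{MNW,BCL}, and for the exploration path to Binder and Richards, see \cite{Ric}. Our Section~\ref{s.arm} needs a rate that is uniform over all domains. It also uses the mesoscopic steps of \cite{LSW04} and the eigenfunction found in \cite{LSW02}.
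\end{itemize}

\subsection{Main statements}

\begin{theorem}\label{t.main}
There is a continuous function $f:\mathbb R\to(0,\infty)$ such that
\[
\lim_{n\to\infty}\ \sup_{0\le p\le1}\Big|\,n^{187/91}\kappa_n(p)-f\big((p-\tfrac12)\,n^{36/91}\big)\Big|=0 .
\]
Moreover, there are $c,C>0$ such that for all $n$ and $p$,
\begin{equation}\label{e.tail}
n^{187/91}\kappa_n(p)\le C\exp\big(-c\,|z|^{91/72}\big),\qquad z=(p-\tfrac12)\,n^{36/91}.
\end{equation}
\end{theorem}

In particular $\PP_{1/2}[|\cC|=n]\sim f(0)\,n^{-96/91}$. The same function counts animals.

\begin{theorem}\label{t.animals}
As $n\to\infty$, uniformly in $t\ge1$,
\[
a_{n,t}=\frac{1}{2\,n^{187/91}}\binom{n+t}{n}\left[f\Big(\frac{n-t}{2(n+t)}\,n^{36/91}\Big)+o(1)\right].
\]
For example, $a_{n,n}\sim\frac{f(0)}{2\sqrt\pi}\,4^n\,n^{-465/182}$.
\end{theorem}

The absence of slowly varying factors comes from the next result. Let $\alpha_1(r)$ be the probability, at $p=\frac12$, that the origin is joined by a black path to distance $r$.

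\begin{theorem}\label{t.arm}
The limit $\lim_{r\to\infty}r^{5/48}\alpha_1(r)$ exists in $(0,\infty)$.
\end{theorem}

Finally we get the thermodynamic consequences of the hypothesis.

\begin{corollary}\label{c.thermo}
There are constants $B,\Gamma_+,\Gamma_-\in(0,\infty)$ such that, as $\eps\downarrow0$,
\[
\theta(\tfrac12+\eps)\sim B\,\eps^{5/36},\qquad
\EE_{1/2\pm\eps}\big[|\cC|;\,|\cC|<\infty\big]\sim\Gamma_\pm\,\eps^{-43/18}.
\]
If $h\downarrow0$ and $(p-\frac12)h^{-36/91}\to z\in\mathbb R$, then
\[
h^{-5/91}\,\EE_p\big[1-e^{-h|\cC|}\big]\longrightarrow
B\max(z,0)^{5/36}+\int_0^\infty(1-e^{-x})\,x^{-96/91}f(zx^{36/91})\,dx .
\]
\end{corollary}

These results are for the triangular lattice only. We do not compute $f$, and we do not prove that it is analytic, as physicists expect.

\subsection{Strategy of proof}

\begin{enumerate}
\item {\bf The normalization} (Section~\ref{s.arm}). We explore from the boundary of a large disc towards its centre. An explicit function of the conformal radius $N$ and of one angle is a martingale, up to an error that is a negative power of $N$ at each scale. These errors are summable, and Theorem~\ref{t.arm} follows.

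\item {\bf Weak convergence} (Section~\ref{s.weak}). The near-critical scaling limit gives the limit law of cluster sizes. The Gaussian law of the perimeter comes from a change of $p$ that is too small for this limit to detect.

\item {\bf Smoothness down to a single site} (Section~\ref{s.fourier}). To each frequency corresponds a scale $r$ at which the interior of one black circuit contributes a random phase of order one. A cluster of diameter $R$ contains at least of order $R/r$ such circuits, with independent interiors. The characteristic function therefore has stretched exponential decay. Fourier inversion is carried out in Section~\ref{s.local}.

\item {\bf Positivity} (Section~\ref{s.positive}). We split a cluster into two conditionally independent parts. The size of the first has a smooth law, and the size of the second can be tuned.
\end{enumerate}

\section*{Notations}

\begin{tabular}{ll}
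$\Lambda(z,r)$, $B(z,r)$ & the square $z+[-r,r]^2$, and the disc of radius $r$ around $z$\\
$d=91/48$ & the dimension of large clusters\\
$L(p)=|p-\frac12|^{-4/3}$ & the correlation length\\
$S(A)=q|A|-p|\partial A|$ & the perimeter fluctuation of an animal\\
$c,C$ & positive constants, which may change from line to line
\end{tabular}

\section{Background on near-critical percolation}

By \cite{DGLZ}, the alternating four-arm probability to distance $r$ is asymptotic to a constant times $r^{-5/4}$. So $L(p)$ is comparable to Kesten's correlation length. A scale $r\ge1$ is called {\bf near-critical} if $p\in[\frac14,\frac34]$ and $r\le K_0L(p)$. Here $K_0$ is arbitrary but fixed, and constants may depend on it. We will use the following known facts.

\begin{itemize}
\item[(B1)] \cite{Kes87,Nol}. At near-critical scales, the RSW bounds hold for both colours. An annulus with radii $r<R$ has a black crossing with probability comparable to $\alpha_1(R)/\alpha_1(r)$. The probability that a site is joined to the boundary of a box, at distance comparable to $r$, has logarithmic derivative $O(r^{3/4})$ in $p$. Also $\theta(p)\asymp\alpha_1(L(p))$ for $p>\frac12$.

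\item[(B2)] \cite{Kes87,Nol}. For $D\ge L=L(p)$, the probability that some finite black cluster of diameter at least $D$ meets $\Lambda(0,L)$ is at most $Ce^{-cD/L}$.

\item[(B3)] \cite{Ngu,BCKS}. Let $Y(z,r)$ be the number of sites of $\Lambda(z,r)$ from which a black path goes to distance $r$. At near-critical scales,
$\EE_p\exp\big(cY(z,r)/(r^2\alpha_1(r))\big)\le C$.

\item[(B4)] \cite{LSW02,Kes86,GPS13}. For fixed $a>0$ we have $\alpha_1(ar)/\alpha_1(r)\to a^{-5/48}$. If $\beta$ is a part of the boundary of a domain $D\supset B(0,N/4)$, then at $p=\frac12$
\[
\frac{\PP[0\lra\beta\text{ in }D]}{\alpha_1(N)}=(1+o(1))\,\frac{\PP[B(0,\eps N)\lra\beta\text{ in }D]}{\PP[B(0,\eps N)\lra\partial B(0,N)]}
\]
as $N\to\infty$ and then $\eps\to0$, uniformly in $D$ and $\beta$. This is the ratio limit theorem given by Kesten's coupling through black circuits.

\item[(B5)] \cite{CN,GPS18,Yao}. Let $R\to\infty$ and $p=\frac12+\lambda_RR^{-3/4}$, with $\lambda_R\to\lambda$. After rescaling by $1/R$, the cluster boundaries and the crossing events of fixed quads converge jointly in law. The limit depends only on $\lambda$. (One may let $\lambda_R$ vary by the stability estimates in \cite[Sections 8--9]{GPS18}.)

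\item[(B6)] \cite[Section 5]{GPS13}. Let $p=\frac12$, let $Q$ be a rhombus of side $r$, and let $KQ$ be its concentric dilate. Count the sites of $Q$ joined to $\partial(KQ)$, and divide by $r^2\alpha_1(r)$. As $r\to\infty$, this variable converges, jointly with the quad crossings in $KQ$, to a measurable function of their limit.
\end{itemize}

\section{Sharp asymptotics for the one-arm probability}\label{s.arm}

In this section $p=\frac12$. A {\bf domain} $D$ is a finite simply connected union of hexagons containing the origin. Let $\phi$ map the unit disc conformally onto $D$, with $\phi(0)=0$, and let $N=|\phi'(0)|$. {\bf Conformal distances} are measured between preimages under $\phi$.

By Beurling's estimate, a hexagon has conformal diameter $O(N^{-1/2})$. We also use the conformal form of RSW \cite{KS}. It says that a monochromatic path from conformal distance $\eta$ to conformal distance $1/100$ of a given point of $\overline D$ has probability $O(\eta^c+N^{-c})$. Both bounds are uniform in $D$.

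\subsection{Cardy's formula with a uniform error}

\begin{lemma}\label{l.cardy}
Let $u_0,u_1,u_2$ be boundary vertices of $D$ at mutual conformal distances at least $1/10$, and let $u_3$ be any other boundary vertex. The crossing probability of this quad differs from Cardy's value by at most $CN^{-c}$. The constants are absolute.
\end{lemma}

\begin{proof}
Let $H_0,H_1,H_2$ be Smirnov's separation probabilities \cite{Smi} for $u_0,u_1,u_2$, and let $F=\sum_je^{2\pi ij/3}H_j$. On the boundary, $F$ takes its values on the sides of the triangle $\Delta$ with vertices $e^{2\pi ij/3}$, and $F(u_3)$ encodes the crossing probability. Let $\Phi$ map the disc conformally onto $\Delta$, sending $w_j=\phi^{-1}(u_j)$ to $e^{2\pi ij/3}$. Cardy's value is encoded in the same way by $\Phi(\phi^{-1}(u_3))$.

Smirnov's argument provides two estimates.
\begin{itemize}
\item[(a)] By conformal RSW, $|F\circ\phi(w)-F\circ\phi(w')|\le C(|w-w'|^c+N^{-c})$ on the closed disc.
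\item[(b)] By colour switching, $|\oint F\,dz|\le C(1+\ell\rho^{-c})$ around a triangle of side $\ell$, parallel to the lattice, at distance $\rho$ from $\partial D$.
\end{itemize}
Let $F_\ell(z)$ be the average of $F$ over the triangle of side $\ell$ centred at $z$. By (b) and Stokes' formula, $|\bar\partial F_\ell|\le C(\ell^{-2}+\ell^{-1}\rho^{-c})$. On $\{|w|\le1-\eta\}$, Koebe's theorem gives $|\phi'|\le CN\eta^{-3}$ and $\rho\ge cN\eta^2$. Take $\ell=N^{1-c_1}$ with $c_1$ small, and let $\eta$ be a still smaller negative power of $N$. Then $\bar\partial(F_\ell\circ\phi)$ and $(F_\ell-F)\circ\phi$ are $O(\eta)$ on that disc. Subtracting a Cauchy transform, we find a holomorphic function $G$ on the unit disc with
\[
G(w)=F\circ\phi\big((1-\eta)w\big)+O(\eta).
\]

By (a), $G$ maps each of the three arcs of the circle into the $O(\eta^c)$-neighbourhood of the corresponding side of $\Delta$. By the maximum principle, $\psi=\Phi^{-1}((1-\eps)G)$ is a self-map of the disc for some $\eps=C\eta^c$. On the circle, $|\psi|\ge1-C\eps$ and $\psi$ has degree one. Hence $\psi=be^k$, where $b$ is a M\"obius automorphism and $-C\eps\le\operatorname{Re}k\le0$. It follows that $|k-k(0)|\le C\eps\log(1/\eps)$ on $\{|w|\le1-\eps\}$.

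So $\psi$ is close to a M\"obius automorphism on that disc. By (a), it sends $(1-\eps)w_j$ to within $O(\eps^c)$ of $w_j$, for $j=0,1,2$. Thus $\psi(w)=w+O(\eps^c)$ there. Using (a) once more and the H\"older continuity of $\Phi$, we get $F\circ\phi=\Phi+O(N^{-c})$ up to the boundary.
\end{proof}

\subsection{One step of the exploration}

A {\bf state} is a domain $D$ together with a black boundary arc $\beta$, the rest of the boundary being white. Let $\vartheta\in[0,2\pi]$ be the length of $\phi^{-1}(\beta)$. We attach three numbers to a state:
\[
H=\PP[0\lra\beta\text{ in }D],\qquad M=N^{-5/48}g(\vartheta),\qquad k(\vartheta)=\int_\vartheta^{2\pi}\sin^{-2/3}(u/2)\,du,
\]
where $g(\vartheta)=\sin^{1/3}(\vartheta/4)$. For $\mathcal L=3\partial_\vartheta^2+\cot(\vartheta/2)\,\partial_\vartheta$, a direct computation gives
\begin{equation}\label{e.ode}
\mathcal Lg=-\tfrac5{48}\,g,\qquad \mathcal Lk=0.
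\end{equation}

Let $\sigma\asymp N^{-c_0}$, with $c_0$ a small absolute constant, and let $\eta=\sigma^{1/10}$. Suppose that $\eta\le\vartheta\le2\pi-\eta$. A {\bf step} consists in exploring the interface from one endpoint of $\beta$, until its radial capacity reaches $\sigma$ or its driving angle has moved by $\sqrt\sigma$. The unexplored component containing $0$ is a new state. We mark its parameters with primes. Clearly $H=\EE[H']$.

\begin{lemma}\label{l.step}
For large $N$, we have $\EE[\log(N/N')]\ge\sigma/8$, and
\[
\EE[M']=M+O(N^{-5/48}\eta^{-3}\sigma^{3/2}),\qquad \EE[k(\vartheta')]=k(\vartheta)+O(\eta^{-3}\sigma^{3/2}).
\]
\end{lemma}

\begin{proof}
Put the starting point at angle $0$. Let $s\le\sigma$ be the final capacity and $W$ the final driving angle. The explored path has conformal diameter $O(\sqrt\sigma)$, by \cite[Lemma 2.1]{LSW04}. Removing the revealed hexagons instead of the path changes angles and $\log N'$ by $O(N^{-c})$, by Beurling's estimate. We take $c_0$ so small that these errors, and the error in Lemma~\ref{l.cardy}, are $O(\sigma^{3/2})$. By Loewner's equation, a boundary point at angle $x$, with $\eta\le|x|\le\pi$, moves to
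\begin{equation}\label{e.loewner}
x+s\cot(x/2)+O(x^{-2}\sigma^{3/2}).
\end{equation}

Fix three well separated angles $x_1,x_2,x_3$ away from $0$. Let $\mathcal K(w,x_1,x_2,x_3)$ be Cardy's function for the four angles. It satisfies
\[
3\partial_w^2\mathcal K+\sum_i\cot\tfrac{x_i-w}2\;\partial_{x_i}\mathcal K=0.
\]
Given the step, the crossing probability of this quad in $D$ is that of the new domain, with the tip as its first marked point. Apply Lemma~\ref{l.cardy} in both domains and expand, using \eqref{e.loewner}. This gives
\[
\partial_w\mathcal K\;\EE[W]+\tfrac12\,\partial_w^2\mathcal K\;\EE[W^2-6s]=O(\sigma^{3/2}).
\]
The first coefficient never vanishes, and we can choose the $x_i$ so that the second does not. Reflecting the $x_i$ changes the sign of their ratio. Hence both $\EE[W]$ and $\EE[W^2-6s]$ are $O(\sigma^{3/2})$.

Since $s+W^2\ge\sigma$, this implies the first assertion. For the other two, apply \eqref{e.loewner} to the other endpoint of $\beta$, expand to second order and use \eqref{e.ode}. The first three derivatives of $g$ and $k$ are $O(\eta^{-8/3})$ in the range concerned.
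\end{proof}

We need two estimates for states outside this range.

\begin{lemma}\label{l.ends}
If $\vartheta<\eta$, then $H\le C\eta^{1/3}\alpha_1(N)$. If $\vartheta>2\pi-\eta$, then shortening $\beta$ so that $\vartheta=2\pi-2\eta+O(N^{-1/2})$ changes $H$ by at most $C\eta^{2/3}\alpha_1(N)$.
\end{lemma}

\begin{proof}
Let $I$ be a boundary arc of conformal length $O(\eta)$, and let $D^*$ be the part of $D$ within conformal distance $1/2$ of its midpoint. Lemma~\ref{l.cardy}, applied in a discretization of $D^*$, shows that a path of a given colour crosses $D^*$ from $I$ with probability $O(\eta^{1/3})$. Such crossings are independent of the arm from $0$ to distance $cN$. Taking $I=\beta$ proves the first claim.

For the second, let $I$ be the complement of the shortened arc. If the connection is lost, then a black path joins $0$ to $I$, and a white path with both ends on $I$ surrounds $0$. Both cross $D^*$. By Harris' inequality, this has probability $O(\eta^{2/3})$.
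\end{proof}

\subsection{Proof of Theorem~\ref{t.arm}}

Set $\gamma(N)=N^{5/48}\alpha_1(N)$. We know that $\gamma(N)=N^{o(1)}$. We first note that, uniformly over states,
\begin{equation}\label{e.soft}
H=\gamma(N)\,M+o(\alpha_1(N))\qquad\text{as }N\to\infty.
\end{equation}
Indeed, the right-hand side of the formula in (B4) has a conformally invariant limit \cite{CN}, and $\phi^{-1}(B(0,\eps N))$ lies between the discs of radii $\eps(1\pm C\eps)$. So $H/\alpha_1(N)$ converges to a continuous function $\tilde g(\vartheta)$, with $\tilde g(0)=0$ and $\tilde g(2\pi)=1$. The convergence is uniform, by compactness in the Carath\'eodory topology. Under exploration, $H$ is a martingale, and in the limit $\vartheta$ is the diffusion with generator $\mathcal L$. By the first part of (B4), $\mathcal L\tilde g=-\frac5{48}\tilde g$. The solutions of this equation that vanish at $0$ are the multiples of $g$. Hence $\tilde g=g$.

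Now let $N_0\ge N_1=2^{j_1}$. Start from the disc of radius $N_0$ with an entirely black boundary. While $2^j<N\le2^{j+1}$ (stage $j$), put $\sigma=2^{-c_0j}$ and $\eta=\eta_j=\sigma^{1/10}$, and repeat the following.
\begin{itemize}
\item If $\vartheta<\eta$, kill the process, and set $H=M=0$.
\item If $\vartheta>2\pi-\eta$, shorten $\beta$ as in Lemma~\ref{l.ends}. We call this a reset.
\item Otherwise, make a step.
\end{itemize}
Stop as soon as $N\le N_1$.

Condition on reaching stage $j$. By Lemma~\ref{l.step}, this stage has $O(1/\sigma)$ steps in expectation. Together they change the expectations of $2^{5j/48}M$ and of $k$ by $O(\eta^{-3}\sigma^{1/2})=O(\eta^2)$. A reset increases the bounded function $k$ by at least $c\eta^{1/3}$. So the expected number of resets is $O(\eta^{-1/3})$. Each reset changes $2^{5j/48}M$ by $O(\eta^2)$, and $H$ by $O(\eta^{2/3}\alpha_1(2^j))$. Adding the effect of killing, we see that stage $j$ changes
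\[
\EE[H]\ \text{ by }\ O(\eta_j^{1/3}\alpha_1(2^j)),\qquad \EE[M]\ \text{ by }\ O(\eta_j^{1/3}2^{-5j/48}).
\]

The black side of the explored path is always joined to the initial circle. So stage $j$ is reached with probability at most $C\alpha_1(N_0)/\alpha_1(2^j)$. Write $o(1)$ for a quantity that tends to $0$ as $N_1\to\infty$, uniformly in $N_0$. Summing over $j\ge j_1$, we get
\begin{align*}
\EE[H_{\rm end}]&=(1+o(1))\,\alpha_1(N_0),\\
\gamma(N_1)\,\EE[M_{\rm end}]&=(1+o(1))\,\gamma(N_1)N_0^{-5/48}+O\Big(\alpha_1(N_0)\sum_{j\ge j_1}\eta_j^{1/3}\,\frac{\gamma(N_1)}{\gamma(2^j)}\Big).
\end{align*}
The last sum is $o(1)$, because $\eta_j$ is a negative power of $2^j$ and $\gamma(N)=N^{o(1)}$. By \eqref{e.soft} at the final state, the two left-hand sides differ by $o(1)\,\alpha_1(N_0)$. Therefore $\gamma(N_1)/\gamma(N_0)=1+o(1)$. So $\log\gamma$ satisfies the Cauchy criterion at infinity. \qed

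\medskip
From now on, we replace $r^2\alpha_1(r)$ by $r^d$ in (B3) and (B6).

\section{Scaling limit of sizes and perimeters}\label{s.weak}

\begin{definition}
For $R\ge1$ and a function $\chi:[0,\infty)\to[0,1]$ that vanishes near $0$, let
\[
w(n,t)=w^\chi_{R,p}(n,t):=R^2p^nq^t\sum_{A:\,|A|=n,\ |\partial A|=t}\chi(\diam A/R),\qquad \bar w(n):=\sum_tw(n,t).
\]
Let $\mu^\chi_{R,p}$ be the measure that gives mass $w(n,t)$ to the point $\big(n/R^d,\ (qn-pt)/R^{d/2}\big)$.
\end{definition}

Attach to each animal a marked site, in a translation covariant way. A sum over animals with weights $p^{|A|}q^{|\partial A|}$ is then the expected sum over the finite clusters marked in a given region, divided by the number of sites in that region.

The number of clusters that cross a rectangle of fixed shape has a geometric tail, uniformly in $p$ and in the size of the rectangle. Indeed, each further cluster requires a new crossing of each colour, and one of the colours has density at most $\frac12$. Consequently,
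\begin{equation}\label{e.count}
\sum_{A:\,\diam A\ge D}p^{|A|}q^{|\partial A|}\le CD^{-2}.
\end{equation}

\subsection{The size}

\begin{proposition}\label{p.size}
Let $\chi$ be continuous, and let $R$ and $p$ be as in (B5). The first marginal of $\mu^\chi_{R,p}$ converges weakly to a finite measure $\nu^\chi_\lambda$. Also, $R^{5/48}\theta(p)$ converges.
\end{proposition}

\begin{proof}
By \eqref{e.count}, it is enough to consider clusters with diameter between $\rho R$ and $R/\rho$. Mark each one by a corner of its bounding lattice rhombus. We must show that the sizes of the clusters marked in a rhombus of side $R$, divided by $R^d$, converge in law jointly with their rescaled diameters. The number of these clusters is uniformly integrable, and they lie in a region of diameter $O(R/\rho)$.

Tile this region by lattice rhombi $Q$ of side $r=\lfloor\eps R\rfloor$. Fix a large $K$, with $K\eps\ll\rho$. Let $X_Q$ be the number of sites of $Q$ joined to $\partial(KQ)$. Let $E_Q$ be the event that $\partial(KQ)$ is joined to distance $\rho R/10$, outside $KQ$. It is independent of $KQ$, and it occurs whenever one of our clusters meets $Q$.

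If a cluster $A$ meets $Q$, then $|A\cap Q|\le X_Q$. Equality holds if $KQ\setminus Q$ contains a black circuit. By Harris' inequality and (B1),
\[
\sum_Q\EE\big[X_Q;\ \text{no such circuit},\ E_Q\big]\le C_\rho\,\eps^{-2}\cdot r^2\alpha_1(Kr)K^{-c}\cdot\frac{\alpha_1(R)}{\alpha_1(Kr)}\le C_\rho K^{-c}R^d .
\]

Next fix $K$ and $\delta>0$. By (B6) and (B3), there is a function $\Psi_Q$ of finitely many quad crossings in $KQ$ such that $\EE_{1/2}|r^{-d}X_Q-\Psi_Q|\le\delta$ for large $r$. We use the same function, translated and rescaled, for all $Q$ and $\eps$.

Couple $p$ and $\frac12$ monotonically. Since $X_Q$ is increasing, (B1) shows that its two values differ by $O_K(\eps^{3/4}r^d)$ in $L^1$. The crossing events agree with probability tending to $1$ as $\eps\to0$. So $\EE_p|r^{-d}X_Q-\Psi_Q|\le2\delta$ when $\eps$ is small, and
\[
\sum_Q\EE\big[\,|X_Q-r^d\Psi_Q|;\ E_Q\big]\le C_{\rho,K}\,\delta R^d .
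\]

Thus, choosing first $K$, then $\delta$ and then $\eps$, we approximate all the variables $|A|/R^d$ in $L^1$ by
\[
\eps^d\sum_{Q:\,A\cap Q\ne\emptyset}\Psi_Q .
\]
These sums converge jointly in law, by (B5). Here we use that the boundaries of a cluster determine which rhombi it meets, and that a macroscopic cluster is unlikely to come close to a rhombus without entering it (the half-plane three-arm bound). This proves the first claim.

The same approximation applies to the number of sites of the infinite cluster in a rhombus of side $R$. By (B2), a connection to infinity may be replaced by a connection to a large multiple of $L(p)$. This number divided by $R^d$ is uniformly integrable by (B3), so its expectation converges. That is the second claim.
\end{proof}

\subsection{The perimeter}

\begin{proposition}\label{p.perimeter}
In the same setting, $\mu^\chi_{R,p}$ converges vaguely on $(0,\infty)\times\mathbb R$ to
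\[
\nu_\lambda^\chi(dx)\,\frac{e^{-s^2/x}}{\sqrt{\pi x}}\,ds,
\]
and no mass escapes to $s=\pm\infty$ over compact sets of $x$.
\end{proposition}

\begin{proof}
Put $m=R^d$. For $y\in\mathbb R$, define $p'=1-q'$ by $q'=q\,e^{-py/\sqrt m}$. Since $|\partial A|=(q|A|-S(A))/p$, we have the identity
\[
\frac{p'^{\,|A|}q'^{\,|\partial A|}}{p^{|A|}q^{|\partial A|}}=\exp\Big(\frac{yS(A)}{\sqrt m}+b\,|A|\Big),\qquad
b=\log\frac{p'}p+\frac qp\log\frac{q'}q=-\frac{y^2+o(1)}{4m}.
\]
Now $p'-p=O(R^{-91/96})=o(R^{-3/4})$. So $p'$ and $p$ lead to the same limit in Proposition~\ref{p.size}. For continuous $\varphi$ with compact support in $(0,\infty)$, it follows that
\[
\int\varphi(x)\,e^{ys}\,d\mu^\chi_{R,p}(x,s)\longrightarrow\int\varphi(x)\,e^{y^2x/4}\,d\nu^\chi_\lambda(x).
\]
This holds for every real $y$, and $e^{y^2x/4}$ is the Laplace transform of the centred Gaussian law of variance $x/2$.
\end{proof}

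\section{Decay of the characteristic function}\label{s.fourier}

For $(\omega_1,\omega_2)\in[-\pi,\pi]^2$, write
\[
\omega_1|A|+\omega_2|\partial A|=\xi|A|+\zeta S(A),\qquad \xi=\omega_1+\frac qp\,\omega_2,\quad\zeta=-\frac{\omega_2}p .
\]
The aim of this section is the following estimate.

\begin{proposition}\label{p.fourier}
If $R$ is near-critical and $\chi$ vanishes on $[0,1)$, then
\[
\Big|\sum_{n,t}w(n,t)\,e^{i(\omega_1n+\omega_2t)}\Big|\le C\exp\Big(-c\,\big(R^d(|\xi|+\zeta^2)\big)^{1/2}\Big).
\]
\end{proposition}

\begin{definition}
Let $z\in5r\mathbb Z^2$. If the annulus $\Lambda(z,2r)\setminus\Lambda(z,r)$ contains a black circuit around $z$, we call the outermost one an {\bf $r$-cell}.
\end{definition}

Condition on all the $r$-cells, and on all the sites that are not strictly inside one. The interiors are then independent percolation configurations. Consider a cluster of diameter larger than $10r$. Its diameter, its lowest leftmost site and the cells that it contains are determined by the conditioning. Up to additive constants, its size and its perimeter are sums of independent contributions, one from each of these cells.

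\subsection{Large clusters contain many cells}

\begin{lemma}\label{l.many}
Let $R$ be near-critical and $r_0\le r\le10^{-4}R$, where $r_0$ is a large constant. Let $k(A)$ be the number of $r$-cells contained in the cluster $A$. For each $a\in(0,1)$,
\[
\EE_p\sum_Aa^{k(A)}\le Ce^{-c(a)R/r},
\]
where the sum is over the clusters of diameter at least $R$ that meet $\Lambda(0,R/10)$.
\end{lemma}

\begin{proof}
Such a cluster crosses one of four rectangles of size $\frac R5\times\frac{3R}5$ in the short direction. Consider one of them, crossed horizontally. Let $\gamma_1$ be its lowest black crossing. Then find the lowest white crossing above $\gamma_1$, and the lowest black crossing $\gamma_2$ above that, and so on. Every black crossing is joined to some $\gamma_j$. By RSW, $\gamma_j$ exists with probability at most $(1-c)^j$. Given $\gamma_j$, the sites above it and the sites outside the rectangle are unexplored.

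Choose at least $cR/r$ disjoint vertical strips of width $100r$, within the horizontal range of the rectangle. In one strip, let $y$ be a highest point of $\gamma_j$ in the middle fifth. Above $y$, the middle fifth is unexplored. It contains a square $\Lambda(z,2r)$, with $z\in5r\mathbb Z^2$, within distance $25r$ of $y$.

Fill in the explored sites afresh, and ask for three black objects:
\begin{itemize}
\item a circuit in $\Lambda(z,2r)\setminus\Lambda(z,r)$;
\item a circuit in $B(y,35r)\setminus B(y,30r)$;
\item a path going up from $\Lambda(z,r)$, inside the middle fifth, that crosses both.
\end{itemize}
By RSW and Harris' inequality, they exist with probability at least $c$. Follow the second circuit, starting from the vertical path. It meets $\gamma_j$ before any other explored site. So in the true configuration the cell at $z$ exists and is joined to $\gamma_j$.

These events are independent for different strips. The conditional expectation of $a^{k(A)}$, for the cluster $A$ of $\gamma_j$, is therefore at most $e^{-cR/r}$. Now sum over $j$.
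\end{proof}

\subsection{The contribution of one cell}

Fix a cell $\Gamma$ with centre $z$. Let $\Theta$ be $\omega_1$ times the number of interior sites joined to $\Gamma$, plus $\omega_2$ times the number of interior perimeter sites of the cluster of $\Gamma$.

\begin{lemma}\label{l.cell}
Let $p\in[\frac14,\frac34]$ and $(\xi,\zeta)\neq0$. There is $r\ge r_0$, with $r^d\asymp(|\xi|+\zeta^2)^{-1}$, such that the following holds provided $r$ is near-critical: for every $r$-cell $\Gamma$,
\[
\big|\EE_p[e^{i\Theta}\mid\Gamma]\big|\le1-c.
\]
\end{lemma}

\begin{proof}
{\it Small frequencies.} Let $r$ be near-critical and $m=r^d$. Put $Q=\Lambda(z,r/2)$. We explore the cluster of $\Gamma$ inside $\Gamma$ in two stages. The first stage explores as much as it can without looking at any site of $Q$. Call its $\sigma$-field $\mathcal G$. The second stage completes the exploration, one site at a time. Suppose that it finds $U$ black and $V$ white sites, and let $S=qU-pV$. Then
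\[
\Theta=\xi U+\zeta S+\text{a $\mathcal G$-measurable term}.
\]

Every site examined in the second stage is equal or adjacent to a site with a black path to distance $r/8$ inside $\Gamma$. By (B3), $\EE[(U+V)^4]\le Cm^4$, uniformly in $\Gamma$. The sites of $\Lambda(z,r/4)$ that are joined to $\Gamma$ are counted in $U$, so $\EE[U]\ge cm$. Given $\mathcal G$, the variable $S$ is a centred random walk stopped at time $U+V$. Wald's identity and Burkholder's inequality give
\[
\EE\Var(S\mid\mathcal G)\asymp m,\qquad\EE[S^4]\le Cm^2 .
\]

We claim that $\EE\Var(U\mid\mathcal G)\asymp m^2$. Only the lower bound needs proof. Let $E$ be the event that $Q\setminus\Lambda(z,r/4)$ has a black crossing. It is independent of $\mathcal G$, and $\PP[E]\le1-c$. Therefore
\[
\EE\Cov(U,1_E\mid\mathcal G)=\sum_x\Cov(1_{x\lra\Gamma},1_E)\ge(1-\PP[E])\sum_{x\in\Lambda(z,r/4)}\PP[x\lra\Gamma]\ge cm .
\]
We used that all the covariances are nonnegative, and that $x\lra\Gamma$ implies $E$ when $x\in\Lambda(z,r/4)$. The claim follows by Cauchy--Schwarz.

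Let $a=|\xi|m$ and $b=|\zeta|\sqrt m$. By the triangle inequality in $L^2$, there is a constant $K$ such that $\EE\Var(\Theta\mid\mathcal G)\ge c(a+b)^2$ whenever $a/b\notin[1/K,K]$. Take a conditionally independent copy $\Theta'$ and use $\cos x\le1-x^2/2+x^4/24$. For such $a,b$,
\[
\big|\EE[e^{i\Theta}]\big|^2\le\EE\cos(\Theta-\Theta')\le1-c(a+b)^2+C(a+b)^4 .
\]
Choose $m$ so that $m(|\xi|+\zeta^2)$ equals a small constant. If $a/b\in[1/K,K]$, divide $m$ by $K^6$. This divides $a/b$ by $K^3$ and takes it out of that interval. In either case, $a+b$ is small and bounded below, as required. The resulting $r$ is at least $r_0$ provided $|\xi|+\zeta^2\le\delta_0$, for some constant $\delta_0>0$.

\smallskip
{\it Large frequencies.} If $|\xi|+\zeta^2>\delta_0$, take $r=r_0$. Every colouring of the interior now has probability at least $c$. Start from the entirely black interior. Making one central site white changes (size, perimeter) by $(-1,1)$. Making its six neighbours white instead changes it by $(-7,6)$. These two vectors generate $\mathbb Z^2$, and $(\omega_1,\omega_2)$ stays away from $0$ in the torus. So the three values of $e^{i\Theta}$ cannot all be close to each other.
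\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.fourier}]
Let $r$ be given by Lemma~\ref{l.cell}. If $r>10^{-4}R$, then \eqref{e.count} suffices. Otherwise, mark each cluster by its lowest leftmost site, and consider those marked in $\Lambda(0,R/10)$. Condition on the cells and their exterior. By Lemma~\ref{l.cell}, a cluster $A$ contributes at most $(1-c)^{k(A)}$ in absolute value. By Lemma~\ref{l.many}, the total is at most $Ce^{-cR/r}$. Finally, $R/r\asymp(R^d(|\xi|+\zeta^2))^{1/d}$ and $d<2$.
\end{proof}

\section{The local limit theorem}\label{s.local}

\subsection{From averages to pointwise bounds}

Let $R$ be near-critical, let $m=R^d$, and let $\chi$ vanish on $[0,1)$. Fourier inversion reads
\begin{equation}\label{e.inv}
w(n,t)=\frac p{4\pi^2}\iint\Big(\sum_{n',t'}w(n',t')\,e^{i\xi(n'-n)+i\zeta(q(n'-n)-p(t'-t))}\Big)\,d\xi\,d\zeta ,
\end{equation}
where we integrate over the image of $[-\pi,\pi]^2$. There is a similar formula for $\bar w$, with $\zeta=0$. By Proposition~\ref{p.fourier}, $w\le Cm^{-3/2}$ and $\bar w\le C/m$. For the same reason,
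\begin{equation}\label{e.lip}
|w(n+k,t+l)-w(n,t)|\le\frac C{m^{3/2}}\Big(\frac{|k|}m+\frac{|qk-pl|}{\sqrt m}\Big),\qquad|\bar w(n+k)-\bar w(n)|\le\frac{C|k|}{m^2}.
\end{equation}

\begin{lemma}\label{l.point}
If $\sum_{|n'-n|\le m}\bar w(n')\le\eps$, then $m\,\bar w(n)+m^{3/2}w(n,t)\le C\eps^{1/4}$ for all $t$.
\end{lemma}

\begin{proof}
Let $u=m^{3/2}w(n,t)$, which is bounded. If $u\ge Cm^{-1/2}$, then by \eqref{e.lip} we have $w\ge\frac12um^{-3/2}$ at $cu^2m^{3/2}$ nearby points. So $cu^3\le\eps$. Otherwise $\eps\ge um^{-3/2}\ge cu^4$. The argument for $\bar w$ is the same, in one dimension.
\end{proof}

Fix $n$ and $t$. For a class $\mathcal A$ of animals, let
\[
\Sigma(\mathcal A)=n^{187/91}\sum_{A\in\mathcal A,\ |A|=n}p^{|A|}q^{|\partial A|}\,\big(1+\sqrt n\;1_{|\partial A|=t}\big).
\]
Note that $187/91=1+2/d$.

\begin{lemma}\label{l.tails}
Let $p\in[\frac14,\frac34]$ and $L=L(p)$. If $D$ is near-critical and $n\ge2D^d$, then
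\[
\Sigma(D\le\diam A<2D)\le Ce^{-cn/D^d}.
\]
If $n\ge2L^d$, then $\Sigma(\diam A\ge L)\le Ce^{-c(n/L^d)^{1/2}}$.
\end{lemma}

\begin{proof}
Consider the clusters with diameter in $[D,2D)$ that are marked in $\Lambda(0,D)$. Their total size is bounded by a sum of boundedly many variables $Y(z,D/2)$. By (B3), the expected number of them with size at least $n/2$ is at most $Ce^{-cn/D^d}$. Apply Lemma~\ref{l.point} with $R=D$. The powers of $n/D^d$ that appear are absorbed in the exponential.

For the second bound, let $x=n/L^d$, and fix a small $\delta>0$. A cluster marked in $\Lambda(0,L)$, of diameter at least $L$ and size at least $n/2$, falls into one of two cases. Either its diameter exceeds $\delta\sqrt xL$, which has probability at most $Ce^{-c\sqrt x}$ by (B2). Or else a sum of $O(1+\delta^2x)$ finitely dependent variables $Y(z,L/2)$ exceeds $xL^d/2$, which has probability at most $Ce^{-cx}$ by (B3). The number of clusters concerned has bounded second moment. So we can apply Lemma~\ref{l.point} with $R=L$.
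\end{proof}

\subsection{Proof of Theorems~\ref{t.main} and~\ref{t.animals}, except for positivity}

Let $R=n^{1/d}$ and $z=(p-\frac12)R^{3/4}=(p-\frac12)n^{36/91}$. Then $n/L(p)^d=|z|^{91/36}$.

\smallskip
{\it The tails.} Suppose that $p\in[\frac14,\frac34]$ and $|z|\ge2$. Summing Lemma~\ref{l.tails} over dyadic $D\le L(p)$, we get
\begin{equation}\label{e.sigma}
\Sigma(\text{all animals})\le C\exp(-c|z|^{91/72}).
\end{equation}
For $|z|\le2$ this also holds: use Lemma~\ref{l.tails} for diameters below $R/2$, and the bounds following \eqref{e.inv} for the rest. If $p\notin[\frac14,\frac34]$, a finite cluster with $n$ sites forces a path of diameter $c\sqrt n$ in the subcritical colour. So \eqref{e.sigma} holds in that case too. This proves \eqref{e.tail}.

\smallskip
{\it The window.} Now let $n\to\infty$ with $z\to\lambda\in\mathbb R$. Take a continuous $\chi$ that equals $0$ on $[0,\rho]$ and $1$ on $[2\rho,\infty)$. Proposition~\ref{p.fourier}, used at scale $\rho R$, bounds the Fourier transform of $\mu^\chi_{R,p}$ by a fixed integrable function on the range of integration in \eqref{e.inv}. In particular, $\nu^\chi_\lambda$ has a continuous density $f_\lambda^\chi$, and hence no atom at $0$. Propositions~\ref{p.size} and~\ref{p.perimeter} then give weak convergence of $\mu^\chi_{R,p}$ on the whole plane. By dominated convergence in \eqref{e.inv}, with $m=n$,
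\begin{equation}\label{e.llt}
n\,\bar w(n)\to f^\chi_\lambda(1),\qquad n^{3/2}w(n,t)\to\frac{f^\chi_\lambda(1)}{2\sqrt\pi}\quad\text{if }qn=pt .
\end{equation}

By Lemma~\ref{l.tails}, the animals of diameter less than $2\rho R$ contribute at most $Ce^{-c\rho^{-d}}$ to $\Sigma$. So $f(\lambda):=\lim_{\rho\to0}f^\chi_\lambda(1)$ exists, and
\[
n^{187/91}\kappa_n(p)\to f(\lambda).
\]
This holds along every sequence with $z\to\lambda$. Hence $f$ is continuous, and the convergence is locally uniform in $z$. By \eqref{e.tail}, it is uniform in $p$.

\smallskip
{\it Animals.} Given $n$ and $t$, choose $p=n/(n+t)$. Then $qn=pt$ and $p-\frac12=\frac{n-t}{2(n+t)}$. If $z\to\lambda$, then \eqref{e.llt} and the same removal of $\chi$ give
\[
n^{187/91}\sqrt n\;a_{n,t}\,p^nq^t\to\frac{f(\lambda)}{2\sqrt\pi}.
\]
By Stirling's formula, $\sqrt n\binom{n+t}np^nq^t\to1/\sqrt\pi$. This last quantity is also bounded below for all $n,t\ge1$, so \eqref{e.sigma} handles the case $|z|\to\infty$. Dividing the two limits proves Theorem~\ref{t.animals}. \qed

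\section{Positivity of the scaling function}\label{s.positive}

Fix $\lambda\in\mathbb R$. Let $R=n^{1/d}$, $p=\frac12+\lambda R^{-3/4}$ and $r=\delta R$, where $\delta$ is a small constant chosen below. Let $\Gamma$ be the $r$-cell at the origin, when it exists. Its cluster has $U$ sites on or outside $\Gamma$, and $X$ sites strictly inside. Let $E$ be the event that $\Gamma$ exists and that its cluster has diameter between $10^3r$ and $10^5r$. Given $\Gamma$, the variable $X$ is independent of $(E,U)$. We will show that
\begin{equation}\label{e.goal}
\PP_p[E,\ U+X=n]\ge c/n .
\end{equation}
The cluster in question lies in $\Lambda(0,10^6r)$. So \eqref{e.goal} gives $\kappa_n(p)\ge c/(nR^2)$, that is, $f(\lambda)>0$.

\subsection{The outer part has a smooth law}

By RSW, $\PP[E]\ge c$, independently of $\delta$. Consider the region between $\Gamma$ and $\Lambda(0,r/2)$. Let $V$ be the number of its sites that are joined, within it, to one of its two boundaries. By (B1), $\EE[U1_E]+\EE[V]\le C\delta^dn$. Let $c_2>0$ be a lower bound, valid for every $\Gamma$, on the conditional probability that $\Gamma$ is joined to $\Lambda(0,r/4)$. Fix $\delta$ so small that, with probability bounded below, $\Gamma$ exists and satisfies
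\begin{equation}\label{e.good}
\PP[E,\ U\le n/4\mid\Gamma]\ge c,\qquad\PP[V>n/4\mid\Gamma]\le c_2/10 .
\end{equation}

Now repeat the proof of Proposition~\ref{p.fourier} at scale $10^3r$, with $\zeta=0$, using only the cells that are disjoint from $\Lambda(0,3r)$. The event $E$ and the circuit $\Gamma$ are measurable with respect to the conditioning used there. We obtain
\[
\EE\,\big|\EE[1_Ee^{i\xi U}\mid\Gamma]\big|\le Ce^{-c(n|\xi|)^{1/2}},\qquad|\xi|\le\pi .
\]
By Markov's inequality and Fourier inversion, there is a set of circuits $\Gamma$, of probability bounded below, for which \eqref{e.good} holds and $u\mapsto\PP[E,U=u\mid\Gamma]$ is $Cn^{-2}$-Lipschitz. For each of them, this function is at least $c/n$ on some interval of length $\eta n$ inside $[0,n/3]$. Here $\eta>0$ is a constant. So \eqref{e.goal} follows from the next lemma.

\subsection{The inner part can be tuned}

\begin{lemma}
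If $\Gamma$ satisfies \eqref{e.good} and $I=[a,a+\eta n]\subset[2n/3,n]$, then $\PP[X\in I\mid\Gamma]\ge c$.
\end{lemma}

\begin{proof}
All probabilities are conditional on $\Gamma$. Let $J$ be a large integer, $\eps=1/(4J)$ and $s=\eps r$. For $0\le j\le J$, define the thin annuli
\[
Z_j=\Lambda(0,r/2-js)\setminus\Lambda(0,r/2-(j+1)s).
\]
Let $G$ be the following increasing event. The circuit $\Gamma$ is joined to $\Lambda(0,r/4)$, and every rectangle of the grid $\frac s3\mathbb Z^2$ with sides $3s$ and $s/3$, contained in $\Lambda(0,r/2)$, has a black crossing in the long direction. By RSW and Harris' inequality, $\PP[G]\ge c(\eps)>0$.

On $G$, each $Z_j$ contains an outermost black circuit $\Gamma_j$, and it is joined to $\Gamma$. Whenever such a circuit exists and is joined to $\Gamma$, let $M_j$ be the number of sites counted in $X$ that lie on or outside $\Gamma_j$. Let $Y_j$ be the number of sites of $Z_j\cup Z_{j+1}$ with a black path to distance $s$. On $G$,
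\[
M_0\le V+Y_0,\qquad M_{j+1}-M_j\le Y_j .
\]

We claim that for small $\eps$, conditionally on $G$, the following three properties hold together with probability at least $1/2$.
\begin{itemize}
\item[(i)] {\it $V\le n/4$.} The rectangle crossings are independent of $V$, and the remaining condition in $G$ costs a factor at least $c_2$. So (i) fails with conditional probability at most $1/10$.

\item[(ii)] {\it $Y_j\le\eta n/4$ for all $j$.} Only $O(1/\eps)$ of the events defining $G$ involve the sites on which $Y_j$ depends. By Harris' inequality, conditioning on $G$ multiplies probabilities concerning $Y_j$ by at most $e^{C/\eps}$. By (B3) and finite-range dependence, $\EE\exp(cY_j/s^d)\le e^{C/\eps}$. So (ii) fails with conditional probability at most $Je^{C/\eps-c\eps^{-d}}$. This tends to $0$, since $d>1$.

\item[(iii)] {\it $M_{J-1}>n$.} On $G$, consider the sites of $\Lambda(0,r/2-10s)\setminus\Lambda(0,r/4+10s)$ with a black path to distance $5s$. They are all counted in $M_{J-1}$. Their number is a sum of order $\eps^{-2}$ finitely dependent variables, with means of order $s^d$ and second moments $O(s^{2d})$. So it exceeds $c\eps^{d-2}r^d$ with probability tending to $1$, and this is larger than $n$ because $d<2$. The event is increasing, so conditioning on $G$ only helps.
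\end{itemize}

When (i)--(iii) hold, the sequence $M_j$ starts below $a$, ends above $n$, and has increments at most $\eta n/4$. So it visits $[a,a+\eta n/4]$. Let $V_j$ be the number of sites strictly inside $\Gamma_j$ that are joined to it within $Z_j\cup Z_{j+1}$. Then $V_j\le Y_j$. Hence, for some deterministic $j<J$,
\[
\PP\big[M_j\in[a,a+\eta n/4],\ V_j\le\eta n/4\big]\ge\frac{\PP[G]}{2J}.
\]

Condition on $\Gamma_j$ and its exterior, which determine $M_j$. The event $\{V_j\le\eta n/4\}$ is decreasing, and so is the existence of a white circuit in $Z_{j+1}$. By Harris' inequality and RSW, requiring that circuit as well costs only a constant factor. Once it is present, $M_j\le X\le M_j+V_j$, and so $X\in I$.
\end{proof}

This completes the proof of Theorem~\ref{t.main}.

\section{Thermodynamic consequences and open questions}

\begin{proof}[Proof of Corollary~\ref{c.thermo}]
Apply Proposition~\ref{p.size} with $R=\eps^{-4/3}$ and $\lambda=1$. It shows that $\eps^{-5/36}\theta(\frac12+\eps)$ converges. The limit $B$ lies in $(0,\infty)$, by (B1) and Theorem~\ref{t.arm}.

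Next, $\EE_p[|\cC|;|\cC|<\infty]=\sum_nn^2\kappa_n(p)$. Put $n=x\,\eps^{-91/36}$. By Theorem~\ref{t.main}, with \eqref{e.tail} as the dominating bound, this sum is asymptotic to $\Gamma_\pm\eps^{-43/18}$, where
\[
\Gamma_\pm=\int_0^\infty x^{-5/91}f(\pm x^{36/91})\,dx .
\]
Finally, $\EE_p[1-e^{-h|\cC|}]=\theta(p)+\sum_n(1-e^{-hn})\,n\,\kappa_n(p)$. Put $n=x/h$ and argue in the same way. The dominating function is $C\min(x,1)\,x^{-96/91}$.
\end{proof}

The physical form of the hypothesis includes one more assertion, which our method does not reach.

\begin{question}
Is $f$ analytic? Does $n^{187/91}\kappa_n(\frac12+zn^{-36/91})$ converge for complex $z$?
\end{question}

We expect the exponent $91/72$ in \eqref{e.tail} to be sharp as $z\to+\infty$, where large clusters are round droplets. As $z\to-\infty$, they should behave like uniformly chosen animals, for which the predicted correction to exponential growth is $1/n$.

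\begin{question}
As $z\to-\infty$, is $f(z)$ asymptotic to $C|z|^{8/3}\exp(-c|z|^{91/36})$ for some $c,C>0$?
\end{question}

\end{document}
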